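\documentclass[12pt]{amsart}
\usepackage{mathptmx,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\def\LL{{\mathcal L}}
\def\JJ{{\mathcal J}}
\def\BB{{\mathcal B}}
\def\Sg{{\mathfrak S}}
\def\VV{{\mathbf V}}
\def\dd{{\mathbf d}}
\def\sep{\,|\,}
\def\Bw{{\textstyle\bigwedge}}
\let\tensor=\otimes
\let\iso=\cong
\let\epsilon=\varepsilon
\let\phi=\varphi

\begin{document}

\title{The equations of the variety of exterior powers}
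\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_t$ be the closure of the set of $t$-th exterior powers of
$m\times n$ matrices, $m\le n$. Bruns and Conca described the points
of $X_t$ in characteristic $0$. We extend their description to all
characteristics, and we determine the ideal of $X_t$, that is, the
relations among the $t$-minors of a generic matrix. In characteristic
$0$ or $p>\min(t,n-t)$ it is generated by explicit quadrics and
cubics. This proves the degree bound conjectured by Bruns, Conca and
Varbaro. In characteristic $0$ we find all minimal generators; the
conjectured list turns out to be incomplete for $t\ge4$. For
$p=\min(t,n-t)$ minimal relations of degree $p$ can occur. We also
show that the ideal generated by the $t$-minors is of fiber type in
characteristic $0$ or $p>t$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $K$ and $K$-vector spaces $V$ and
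$W$ of dimensions $m\le n$. The exterior powers $\Bw^t\phi$ of the
linear maps $\phi\colon V\to W$ form a subset $Y_t$ of
$$
\LL_t=\Hom_K\bigl(\Bw^tV,\Bw^tW\bigr)=\Bw^tV^*\tensor\Bw^tW.
$$
Our subject is its Zariski closure $X_t=X_t(V,W)$ and the ideal
$\JJ$ of $X_t$ in the polynomial ring $S=K[\LL_t]$. The ring $S/\JJ$
is the algebra $A_t$ generated by the $t$-minors of a generic
$m\times n$ matrix, and so $\JJ$ is the ideal of relations among these
minors. For $t=m$ it is generated by the Pl\"ucker relations.

Let $X(V,W)$ and $Y(V,W)$ be the unions of all $X_t$ and of all $Y_t$
in the algebra $\Bw V^*\tensor\Bw W$. The main theorem of Bruns and
Conca \cite[Theorem 1.1]{BC} says that in characteristic $0$ one
obtains $X(V,W)$ from $Y(V,W)$ by repeated multiplication with tensors
$\alpha\tensor y$, $\alpha\in V^*$, $y\in W$. This describes the
points of $X_t$, but not its equations. Bruns and Conca showed that
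equations of degree $\le3$ suffice away from the singular locus, and
suggested that they suffice everywhere \cite[Remark 6.9]{BC}.

We will remove the hypothesis on the characteristic from their
theorem and complete it by the equations. To write them down, let
$\epsilon_1,\dots,\epsilon_d$ be the standard basis of $K^d$ and
identify $\Bw(V\tensor K^d)$ with $(\Bw V)^{\tensor d}$. Let $E_{ij}$
be the derivation of $\Bw(V\tensor K^d)$ that sends
$v\tensor\epsilon_j$ to $v\tensor\epsilon_i$ and kills
$v\tensor\epsilon_k$ for $k\ne j$. It moves one vector from the $j$-th
tensor factor to the $i$-th. Therefore
$$
c=E_{12}E_{21}\qquad\text{and}\qquad z=E_{12}E_{23}E_{31}
$$
act on $(\Bw^tV)^{\tensor2}$ and $(\Bw^tV)^{\tensor3}$, respectively,
and likewise for $W$. For a variable element $x\in\LL_t$ the matrix
entries of
\begin{equation}\label{comm}
c\circ x^{\tensor2}-x^{\tensor2}\circ c\qquad\text{and}\qquad
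z\circ x^{\tensor3}-x^{\tensor3}\circ z
\end{equation}
are quadrics and cubics in $S$. They lie in $\JJ$ because the $E_{ij}$
are natural in $V$.

\begin{theorem}\label{main}
Let $1\le t\le m\le n$.
\begin{itemize}
\item[(a)] In every characteristic, $X(V,W)$ is the smallest set that
contains $Y(V,W)$ and is stable under multiplication by all
$\alpha\tensor y$, $\alpha\in V^*$, $y\in W$.
\item[(b)] If $\chara K=0$ or $\chara K>\min(t,n-t)$, then the entries
of \eqref{comm} generate $\JJ$.
\item[(c)] In every characteristic, $\JJ$ is the saturation of the
ideal generated by its quadrics and cubics.
\end{itemize}
\end{theorem}

That cubics are needed was found by Bruns \cite{B}. In characteristic
$0$, Bruns, Conca and Varbaro \cite{BCV} determined the quadrics in
$\JJ$, constructed two families of minimal cubics, and conjectured
that these relations generate $\JJ$ \cite[Conjecture 2.12]{BCV}; see
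also Bruns and Varbaro \cite{BVa}. Huang, Perlman, Polini, Raicu and
Sammartano \cite{HPPRS} proved the conjecture for $t=2$. To our
knowledge, generation in degree $\le3$ for all $m,n$ was open for
every $t\ge3$.

Theorem \ref{main} confirms the conjectured degrees. The conjectured
list of generators, however, must be enlarged. As in \cite{BCV} we
index the Schur modules so that $L_{(k)}V=\Bw^kV$. Thus
$L_\lambda V\neq0$ if and only if $\lambda_1\le m$. Set
$$
\lambda(a,b)=(t+a,\,t+b,\,t-a-b),\qquad
\mu(a,b)=(t+a+b,\,t-b,\,t-a).
$$

\begin{theorem}\label{cubics}
Let $\chara K=0$. As a module over $G=\GL(V)\times\GL(W)$, the space
$\JJ_3/S_1\JJ_2$ of minimal cubic relations is isomorphic to
$$
\bigoplus_{\substack{a\ge b\ge1\\ a+b\le t}}
\bigl(L_{\lambda(a,b)}V\tensor L_{\mu(a,b)}W^*\bigr)\oplus
\bigl(L_{\mu(a,b)}V\tensor L_{\lambda(a,b)}W^*\bigr).
$$
\end{theorem}

The two families of \cite{BCV} are the summands with $a=b$ and
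$a=b+1$. Consequently \cite[Conjecture 2.12]{BCV} is true if and only
if $t\le3$, $m\le t+2$ or $n\le t+3$. The first missing relation is
$L_{(7,5)}V\tensor L_{(8,3,1)}W^*$, among the $4$-minors of a
$7\times8$ matrix.

In view of Theorem \ref{main}(c) one might expect quadrics and cubics
to generate $\JJ$ always, or at least if
$\chara K>\min(t,m-t,n-t)$, the non-exceptional case of \cite{BC}.
Both expectations are wrong. The inequality in Theorem \ref{main}(b)
cannot even be relaxed to $\ge$.

\begin{theorem}\label{counter}
Let $\chara K=p\ge5$, $t=p^2-p$, $m=p^2-1$ and $n=p^2$. Then $\JJ$ has
a minimal generator of degree $p$.
\end{theorem}

Theorem \ref{main}(a) follows from an explicit affine chart of $X_t$
(Section \ref{local}). For the equations we work with tensor powers
instead of symmetric powers, as in \cite{BCV}, and regard
$(\Bw^tV)^{\tensor d}$ as a weight space for $\GL_d$. Skew Howe
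duality then turns the problem into one about extending a linear map
between weight spaces to an equivariant map (Section \ref{cycles}).
Its solution gives Theorem \ref{main}(b) and also the presentation of
the Rees algebra of a determinantal ideal (Section \ref{ideal}). The
minimal cubics are explained by an outer automorphism of
$\mathfrak{gl}_3$ (Section \ref{mincub}), and the relations of degree
$p$ by a non-split extension of $\GL_p$-modules (Section \ref{high}).

\medskip

\noindent\emph{Conventions.}\enspace We fix bases $e_1,\dots,e_m$ of
$V$ and $y_1,\dots,y_n$ of $W$; the first indexes rows and the second
columns. The generic matrix is $X$, its minors are written
$[I\sep J]$, and $x_{I,J}\in S$ is the variable that maps to
$[I\sep J]$. The minors of another matrix $B$ are $[I\sep J]_B$.
Subscripts on $S$ and $\JJ$ denote graded components, and
$X_0=Y_0=\{1\}$. Modules over algebraic groups are rational and of
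finite dimension. The dominance order is $\unrhd$.

\section{Local structure and orbits}\label{local}

In this section the characteristic is arbitrary. Set $I_0=(1,\dots,t)$
and $\delta=[I_0\sep I_0]$. Over $K[X][\delta^{-1}]$ there is a unique
factorization
$$
X=\begin{pmatrix}1&0\\P&1\end{pmatrix}
\begin{pmatrix}C&0\\0&D\end{pmatrix}
\begin{pmatrix}1&Q\\0&1\end{pmatrix}
$$
with $C$ of size $t\times t$. Let $B$ be the transpose of $C^{-1}$. We
use indices $i,j\le t$ and $k,l>t$, and write $B\tensor D$ for the
matrix with entry $B_{ij}D_{kl}$ in row $(i,j)$ and column $(k,l)$.
Let $\Sigma$ be the variety of $t^2\times(m-t)(n-t)$ matrices of rank
$\le1$.

\begin{proposition}\label{chart}
The functions $\delta$, $P$, $Q$, $B\tensor D$ define an isomorphism
$$
\{x\in X_t:\delta(x)\ne0\}\iso
K^*\times K^{t(m-t)}\times K^{t(n-t)}\times\Sigma.
$$
\end{proposition}

\begin{proof}
Let $R$ be the algebra generated by $\delta^{\pm1}$ and the entries of
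$P$, $Q$ and $B\tensor D$. The matrices $P,Q,D$ and the invertible
matrix $C$ can be prescribed freely. Multiplying both $C$ and $D$ by
$\kappa\in K^*$ fixes $B\tensor D$ and multiplies $\delta$ by
$\kappa^t$. Hence the values of $(\delta,P,Q,B\tensor D)$ are dense in
the product above, and $R$ is its coordinate ring. We must show that
$R=A_t[\delta^{-1}]$.

Let $I_{ik}$ arise from $I_0$ by putting $k$ in the place of $i$. The
matrix $X$ is the sum of $\binom1P\,C\,(1\ \ Q)$ and $\diag(0,D)$, and
the cofactors of $C$ are the $\delta B_{ij}$. So
\begin{equation}\label{near}
\begin{gathered}
{}[I_{ik}\sep I_0]=\delta P_{ki},\qquad
[I_0\sep I_{jl}]=\delta Q_{jl},\\
[I_{ik}\sep I_{jl}]=\delta(P_{ki}Q_{jl}+B_{ij}D_{kl}).
\end{gathered}
\end{equation}
This gives $R\subset A_t[\delta^{-1}]$. Conversely, the $t$-minor of
$\diag(C,D)$ with rows $I$ and columns $J$ vanishes unless $I$ and $J$
have equally many entries $>t$. In that case Jacobi's formula for the
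minors of an inverse shows that it equals
\begin{equation}\label{jacobi}
\pm\delta\,[I_0\setminus I\sep I_0\setminus J]_B\,
[I\setminus I_0\sep J\setminus I_0]_D,
\end{equation}
with the sign $+$ if $I=J$. The two minors have the same size, so
their product is a polynomial in the $B_{ij}D_{kl}$. By the
Cauchy--Binet formula all $t$-minors of $X$ lie in $R$.
\end{proof}

Let $s=h=0$, or $1\le s\le t$ and $1\le h\le m-t$. Denote by
$\dd(s,h)\in\LL_t$ the matrix with entry $1$ in the positions $(I,I)$
for which
$$
\{1,\dots,t-s\}\subset I\subset\{1,\dots,t+h\},
$$
and $0$ elsewhere. These are the nonzero normal forms of
\cite[Section 2]{BC}.

\begin{lemma}\label{normal}
Every nonzero $x\in X_t$ is $G$-conjugate to some $\dd(s,h)$.
\end{lemma}

\begin{proof}
After permuting the bases we have $\delta(x)\ne0$. In the coordinates
of Proposition \ref{chart}, multiplication on the left and right by
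block unitriangular matrices as in the factorization of $X$ translates
$P$ and $Q$. On the locus $P=Q=0$, block diagonal matrices rescale
$\delta$ and perform arbitrary, independent row and column operations
on $B$ and $D$. These statements are clear for the points
$\Bw^t\phi$, and they extend to the whole chart by density.

So we may assume that $x$ has coordinates $P=Q=0$ and $B\tensor D$,
where $B=\diag(0,\dots,0,1,\dots,1)$ has rank $s$ and
$D=\diag(1,\dots,1,0,\dots,0)$ has rank $h$. If $B\tensor D=0$, we
take $s=h=0$. By \eqref{jacobi}, $x=\delta(x)\,\dd(s,h)$, and the
scalar is removed by a homothety of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
With $\psi=\sum_{i=t-s+1}^{t+h}e_i^*\tensor y_i$ we have
$$
\dd(s,h)=(e_1^*\tensor y_1)\cdots(e_{t-s}^*\tensor y_{t-s})\cdot
\Bw^s\psi.
$$
By Lemma \ref{normal}, every element of $X(V,W)$ therefore arises from
$Y(V,W)$ as claimed. For the converse let $\phi\colon V\to W$ be
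linear. Then
$$
\Bw^t(\phi+\kappa\,\alpha\tensor y)
=\Bw^t\phi+\kappa\,(\alpha\tensor y)\cdot\Bw^{t-1}\phi,
\qquad\kappa\in K.
$$
Since $X_t$ is a closed cone, it contains the coefficient of $\kappa$.
Thus multiplication by $\alpha\tensor y$ maps $Y_{t-1}$, and hence
$X_{t-1}$, into $X_t$.
\end{proof}

The classification of the orbits and the singular locus, found in
\cite{BC} for characteristic $0$, carry over as well.

\begin{corollary}
In every characteristic, $X_t$ consists of $t(m-t)+2$ orbits of $G$.
If $1<t<m$ and $n>t+1$, then its singular points are exactly those of
rank $\le1$.
\end{corollary}

\begin{proof}
By \cite[Proposition 2.2, Remark 2.4]{BC}, the $\dd(s,h)$ lie in $X_t$
and are distinguished by two $G$-invariants, rank and small rank, in
every characteristic. This gives the number of orbits. Under the
stated inequalities, $\Sigma$ is singular exactly at its vertex, which
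corresponds to the points of rank $1$. The point $0$ lies in their
closure.
\end{proof}

\begin{remark}
Proposition \ref{chart} is an explicit local structure theorem in the
spirit of Brion, Luna and Vust \cite{BLV}. A smaller chart, contained
in the smooth locus, is given in \cite[Theorem 6.4]{BC}. For $V=W$ the
variety $X_t$ is a reductive monoid, and its orbits are also
accessible through the theory of Putcha and Renner \cite{PR}.
\end{remark}

\section{Cycles and equivariant extensions}\label{cycles}

Fix integers $0\le\omega_1,\dots,\omega_d\le m$ with sum $N$, and
consider the $\GL_d$-modules
$$
T=\Bw^N(V\tensor K^d),\qquad T'=\Bw^N(W\tensor K^d).
$$
The weight spaces of $T$ are
$T_\nu=\Bw^{\nu_1}V\tensor\dots\tensor\Bw^{\nu_d}V$, and therefore
$$
\Hom_K(T_\omega,T'_\omega)=\LL_{\omega_1}\tensor\dots\tensor
\LL_{\omega_d}.
$$
The $E_{ij}$ are the matrix units of $\mathfrak{gl}_d$. A permutation
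matrix permutes the indices of the $E_{ij}$, and it permutes the
tensor factors of $T_\nu$ up to a sign that is the same for $T'_\nu$.
So we can renumber $1,\dots,d$ freely.

We need some results from representation theory. A module has a
\emph{Weyl filtration} (a \emph{good filtration}) if it is filtered by
Weyl modules $\Delta(\lambda)$ (by their duals), and it is
\emph{tilting} if it has both.
\begin{itemize}
\item[(R1)] The exterior powers of $K^d$ and their duals are tilting.
So are tensor products, direct sums and direct summands of tilting
modules \cite[II.E]{Jan}. In particular $T$ and $T'$ are tilting.
\item[(R2)] $\Ext^1(M,M')=0$ if $M$ has a Weyl filtration and $M'$ a
good filtration. Moreover, $\Ext^1(\Delta(\lambda),\Delta(\mu))\ne0$
implies $\mu\rhd\lambda$ \cite[II.4.13, II.2.14]{Jan}.
\item[(R3)] Every $\GL_d$-equivariant map $T\to T'$ is a linear
combination of maps $\Bw^N(\phi\tensor1)$, $\phi\in\Hom_K(V,W)$.
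\end{itemize}
For $V=W$, (R3) is skew Howe duality. It is due to Howe \cite{Ho} in
characteristic $0$ and to Donkin \cite[Proposition 3.11]{Do} in
general; see also \cite{AR,BEEO}. The stated form follows by applying
that case to $V\oplus W$. In characteristic $0$ all modules are
semisimple, and (R1) and (R2) are trivial.

Let $U$ be the universal enveloping algebra of $\mathfrak{gl}_d$,
graded by $\deg E_{ij}=\epsilon_i-\epsilon_j\in\mathbb Z^d$, and let
$U^0$ be its component of degree $0$.

\begin{definition}
A \emph{cycle} of length $k$ is a product
$E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ki_1}$ in which the indices
$i_1,\dots,i_k$ are distinct and $\omega_{i_1}\le\omega_{i_l}$ for
all $l$.
\end{definition}

The cycles generate $U^0$. In fact, a commutative monomial of degree
$0$ in the $E_{ij}$ is a directed graph with equal indegree and
outdegree at each vertex. Its edges decompose into simple closed
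paths, each of which can be started where $\omega$ is smallest. Now
use the Poincar\'e--Birkhoff--Witt theorem and induction on the number
of factors. The cycles of length $1$ act on $T_\omega$ and
$T'_\omega$ by the same scalars.

The characteristic will enter through the condition
\begin{equation}
\chara K=0\quad\text{or}\quad
\chara K>\min(\omega_j,\,r-\omega_i)\ \text{ for all }i\ne j,
\tag{$*_r$}
\end{equation}
where $r=m$ or $r=n$. Clearly $(*_n)$ implies $(*_m)$.

\begin{lemma}\label{generate}
\textup{(a)} Let $i\ne j$, $\nu_i\ge\nu_j$ and
$k=\min(\nu_j,m-\nu_i)$. If $\chara K=0$ or $\chara K>k$, then
$E_{ij}\colon T_\nu\to T_{\nu+\epsilon_i-\epsilon_j}$ is surjective.

\textup{(b)} Under $(*_m)$, the space $U\Gamma$ is $\GL_d$-stable for
every subspace $\Gamma\subset T_\omega$. Under $(*_n)$, the same holds
for $\Gamma\subset T_\omega\oplus T'_\omega$.

\textup{(c)} Under $(*_m)$, both $M=UT_\omega$ and $T/M$ have Weyl
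filtrations, and $M=T$ if $\omega_1=\dots=\omega_d$.
\end{lemma}

\begin{proof}
(a) Consider the subgroup $\SL_2$ with indices $i,j$. Over it,
$\Bw(V\tensor K^d)\iso(\Bw K^d)^{\tensor m}$ is a direct sum of tensor
powers of $K^2$. So the direct summand
$\bigoplus_lT_{\nu+l(\epsilon_i-\epsilon_j)}$ is filtered by modules
$\Sym^hK^2$. Since the terms with $l>k$ vanish, we have
$h\le\nu_i-\nu_j+2k$. It suffices to check surjectivity on each
$\Sym^hK^2=K[u,v]_h$, where $E_{ij}=u\,\partial/\partial v$. A
monomial $u^av^b$ with $a-b=\nu_i-\nu_j+2$ has $a\ge1$ and $b+1\le k$.
It is the image of $u^{a-1}v^{b+1}/(b+1)$.

(b) An elementary matrix acts as $\sum_l\kappa^lE_{ij}^{(l)}$, where
$E_{ij}^{(l)}$ is the divided power. On $\Gamma$ the terms with
$l>\min(\omega_j,r-\omega_i)$ vanish for reasons of weight, and in the
others $E_{ij}^{(l)}=E_{ij}^l/l!$. So $g\Gamma\subset U\Gamma$ for all
elementary and all diagonal matrices $g$. Hence
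$gU\Gamma=(gUg^{-1})g\Gamma\subset U\Gamma$.

(c) We may assume $\omega_1\ge\dots\ge\omega_d$. First we show by
induction that $T_\nu\subset M$ for every partition
$\nu\unrhd\omega$. If $\nu\ne\omega$, let $j$ be the first index with
$\nu_j<\omega_j$, and let $i$ be the last index before $j$ with
$\nu_i>\omega_i$. Then $\nu'=\nu-\epsilon_i+\epsilon_j$ is a partition
with $\nu\rhd\nu'\unrhd\omega$ and
$\nu'_i\ge\omega_i\ge\omega_j\ge\nu'_j$. By (a),
$T_\nu=E_{ij}T_{\nu'}\subset M$.

By (R2), a Weyl filtration of $T$ can be arranged so that the factors
$\Delta(\lambda)$ with $\lambda\unrhd\omega$ come first. They make up
a submodule $M_1$. It is generated by vectors of such weights
$\lambda$, whence $M_1\subset M$. The other factors do not have the
weight $\omega$, whence $M\subset M_1$. If $\omega$ is constant, every
partition of $N$ with at most $d$ parts dominates it, and $M_1=T$.
\end{proof}

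For $H\subset\{1,\dots,d\}$ let $\GL_H\subset\GL_d$ be the general
linear group on the coordinates in $H$. Let
$Z_H\subset\Hom_K(T_\omega,T'_\omega)$ be the span of the tensors
$x_1\tensor\dots\tensor x_d$ for which there is a single $\phi$ with
$x_i=\Bw^{\omega_i}\phi$ for all $i\in H$. We write $Z$ for
$Z_{\{1,\dots,d\}}$.

\begin{proposition}\label{extend}
For a linear map $f\colon T_\omega\to T'_\omega$ consider the
following conditions:
\begin{itemize}
\item[(i)] $f\in Z_H$;
\item[(ii)] $f$ extends to a $\GL_H$-equivariant map $T\to T'$;
\item[(iii)] $f$ commutes with all cycles whose indices lie in $H$.
\end{itemize}
In every characteristic, \textup{(i)} and \textup{(ii)} are equivalent
and imply \textup{(iii)}. Under $(*_n)$ all three are equivalent.
\end{proposition}

\begin{proof}
We may assume $H=\{1,\dots,h\}$. Write $f=\sum f_\beta\tensor\beta$,
where $\beta$ runs through a basis of
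$\LL_{\omega_{h+1}}\tensor\dots\tensor\LL_{\omega_d}$. The sum of the
$T_\nu$ with $\nu_i=\omega_i$ for all $i>h$ is a direct summand of $T$
over $\GL_H$. It is the tensor product of an exterior power of
$V\tensor K^h$ and the trivial module
$\bigotimes_{i>h}\Bw^{\omega_i}V$, and the same applies to $T'$. So
each condition holds for $f$ if and only if it holds for all
$f_\beta$, with $h$ in place of $d$. We may therefore assume $h=d$.

Now (i)$\iff$(ii) is (R3), and (ii)$\implies$(iii) is clear. Assume
$(*_n)$ and (iii), and set $M=UT_\omega$ and $M'=UT'_\omega$. Give
$T'$ the bilinear form for which the exterior monomials in the
$y_a\tensor\epsilon_i$ are orthonormal. The adjoint of $g\in\GL_d$ is
then its transpose, and different weight spaces are orthogonal. Let
$R$ be the orthogonal complement of $M'$. It is the largest submodule
of $T'$ that does not have the weight $\omega$. Being the
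contravariant dual of $T'/M'$, it has a good filtration by Lemma
\ref{generate}(c), applied to $W$.

The graph $\Gamma\subset T_\omega\oplus T'_\omega$ of $f$ is stable
under $U^0$ by (iii). Hence the $\GL_d$-module $U\Gamma$ satisfies
$(U\Gamma)_\omega=U^0\Gamma=\Gamma$. It follows that $U\Gamma\cap T'$
does not have the weight $\omega$, and so lies in $R$. Since $U\Gamma$
projects onto $M$, it defines an equivariant map $M\to T'/R$ that
equals $f$ in weight $\omega$. By (R2) we have $\Ext^1(M,R)=0$, so
this map lifts to $M\to T'$. Also $\Ext^1(T/M,T')=0$, so the lift
extends to $T$. As $R_\omega=0$, the result extends $f$.
\end{proof}

The next theorem is the source of the degree bound. The idea is to cut
a long cycle along a chord.

\begin{theorem}\label{three}
Assume $(*_n)$. If $f\colon T_\omega\to T'_\omega$ commutes with all
cycles of length $2$ and $3$, then $f\in Z$.
\end{theorem}

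\begin{proof}
By Proposition \ref{extend} it is enough to show that $f$ commutes
with every cycle $\gamma$. We use induction on its length $k\ge4$.
After renumbering, $\gamma=E_{12}E_{23}\cdots E_{k1}$, and
$\omega_1\le\omega_3$. The sets
$$
H=\{1,2,3\}\qquad\text{and}\qquad H'=\{1,3,4,\dots,k\}
$$
have fewer than $k$ elements. By induction and Proposition
\ref{extend}, $f$ has a $\GL_H$-equivariant extension $g$ and a
$\GL_{H'}$-equivariant extension $g'$. Both commute with $E_{31}$. So
they agree on $E_{31}T_\omega$, which is all of
$T_{\omega+\epsilon_3-\epsilon_1}$ by Lemma \ref{generate}(a). For
$v\in T_\omega$ the vector $w=E_{34}\cdots E_{k1}v$ lies in this
weight space. Therefore
$$
f(\gamma v)=g(E_{12}E_{23}w)=E_{12}E_{23}\,g(w)
=E_{12}E_{23}\,g'(w)=\gamma f(v),
$$
as desired.
\end{proof}

\section{The defining ideal}\label{ideal}

Take $\omega=(t,\dots,t)$ with $d$ entries. Composing a linear form
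$\ell$ on $S_d$ with the multiplication
$(\LL_t^*)^{\tensor d}\to S_d$ gives a tensor
$$
f_\ell\in\LL_t^{\tensor d}=\Hom_K(T_\omega,T'_\omega).
$$
In every characteristic this identifies $S_d^*$ with the space of
tensors that are invariant under all permutations of the factors.
Evaluation at $x$ corresponds to $x^{\tensor d}$.

\begin{lemma}\label{dual}
\textup{(a)} For $h\le d$, the form $\ell$ vanishes on $S_{d-h}\JJ_h$
if and only if $f_\ell\in Z_H$ for all $H$ with $h$ elements.

\textup{(b)} If $\ell$ vanishes on all degree $d$ multiples of the
entries of \eqref{comm}, then $f_\ell$ commutes with all cycles of
length $2$ and $3$.

\textup{(c)} A tensor that lies in $Z_H$ for all $H$ with two elements
is of the form $f_\ell$.
\end{lemma}

\begin{proof}
Let $R$ be a subspace of $(\LL_t^*)^{\tensor h}$ and $\bar R$ its
image in $S_h$. Then $\ell$ vanishes on $S_{d-h}\bar R$ if and only if
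$f_\ell\in R^\perp\tensor\LL_t^{\tensor(d-h)}$. By the symmetry of
$f_\ell$, the first $h$ positions can be replaced by any others.

For (a) let $R$ be the annihilator of all $(\Bw^t\phi)^{\tensor h}$,
so that $\bar R=\JJ_h$. For (b) let $R$ be spanned by the matrix
entries of the linear map $f\mapsto cf-fc$ (for $h=2$) or
$f\mapsto zf-fz$ (for $h=3$). Part (c) holds because the elements of
$Z_{\{i,j\}}$ are invariant under the transposition of $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
The hypothesis is $(*_n)$. Let $\JJ'\subset\JJ$ be the ideal generated
by the entries of \eqref{comm}, and let $\ell\in S_d^*$ vanish on
$\JJ'_d$. Lemma \ref{dual}(b) and Theorem \ref{three} give
$f_\ell\in Z$. So $\ell$ vanishes on $\JJ_d$, and we conclude that
$\JJ'_d=\JJ_d$.
\end{proof}

For part (c) we use the chart of Section \ref{local}. The first step
of the proof is a variant of \cite[Lemma 6.5]{BC}.

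\begin{proof}[Proof of Theorem \ref{main}(c)]
Now let $\JJ'$ be generated by $\JJ_2$ and $\JJ_3$. Since $\JJ$ is
prime and contains no variable, it is enough to show that $\JJ'$ and
$\JJ$ agree after the inversion of any one variable. By symmetry we
can take $x_{I_0,I_0}$, which we again call $\delta$. Say that
$x_{I,J}$ has type $(a,b)$ if $I$ has $a$ entries $>t$ and $J$ has $b$
entries $>t$.

We claim that $(S/\JJ')[\delta^{-1}]$ is generated by $\delta^{-1}$
and the variables with $a,b\le1$. It suffices to express
$\delta x_{I,J}$ modulo $\JJ_2$ by variables with smaller $a+b$
whenever $\max(a,b)\ge2$. If $a=0$ or $b=0$, a Pl\"ucker relation does
this. Let $a,b\ge1$. Call two pairs of $t$-sets adjacent if one arises
from the other by exchanging an element of the first set with a
different element of the second. In the standard basis, the
off-diagonal entries of $c$ are $\pm1$ for adjacent pairs and $0$
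otherwise. Choose $(I_1,I_2)$ adjacent to $(I_0,I)$. The entry of the
first commutator in \eqref{comm} with indices $(I_1,I_2)$ and
$(I_0,J)$ is the sum of $\pm\delta x_{I,J}$ and a linear combination
of products of two variables. Their types are
\begin{gather*}
(a',0)\text{ and }(a-a',b)\quad\text{with }1\le a'\le a,\\
\text{or}\quad(1,1)\text{ and }(a-1,b-1).
\end{gather*}
This proves the claim.

Set $u_{ik}=x_{I_{ik},I_0}$, $v_{jl}=x_{I_0,I_{jl}}$ and
$w_{ij,kl}=\delta x_{I_{ik},I_{jl}}-u_{ik}v_{jl}$. Together with
$\delta^{\pm1}$ these elements generate $(S/\JJ')[\delta^{-1}]$. By
\eqref{near} they map to $\delta P_{ki}$, $\delta Q_{jl}$ and
$\delta^2B_{ij}D_{kl}$. The ideal of $\Sigma$ is generated by
$2$-minors. So by Proposition \ref{chart} it remains to show that
$\JJ'$ contains each
$$
q=w_{ij,kl}\,w_{i'j',k'l'}-w_{ij,k'l'}\,w_{i'j',kl}\in\JJ_4.
$$
Modulo $\delta$ one has
$$
q\equiv u_{ik}u_{i'k'}\,v_{jl}v_{j'l'}-u_{ik'}u_{i'k}\,v_{jl'}v_{j'l}.
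$$
The three-term Pl\"ucker relations give
$u_{ik}u_{i'k'}\equiv u_{ik'}u_{i'k}$ and
$v_{jl}v_{j'l'}\equiv v_{jl'}v_{j'l}$ modulo $\delta$ and $\JJ_2$.
Hence $q\equiv\delta q'$ modulo $S\JJ_2$ for a cubic $q'$. As $\JJ$ is
prime, $q'\in\JJ_3$, and so $q\in\JJ'$.
\end{proof}

Theorem \ref{three} allows weights that are not constant, and this
gives access to the Rees algebra of the ideal $I_t(X)\subset K[X]$ of
$t$-minors. The Rees algebra is the quotient of the bigraded ring
$K[X]\tensor S=K[\LL_1\times\LL_t]$ by the ideal spanned by the
bihomogeneous polynomials that vanish at all pairs $(\phi,\Bw^t\phi)$.
Its presentation is mentioned as an open problem in \cite{HPPRS},
where it is found for the $2$-minors of a $3\times n$ matrix.

\begin{theorem}\label{rees}
Suppose that $\chara K=0$ or $\chara K>t$. Then $I_t(X)$ is of fiber
type. More precisely, the defining ideal of its Rees algebra is
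generated by $\JJ_2$, $\JJ_3$ and the linear syzygies of the
$t$-minors.
\end{theorem}

\begin{proof}
The listed elements are the relations of bidegrees $(0,2)$, $(0,3)$
and $(1,1)$. There is no nonzero relation of bidegree $(2,0)$. Let
$\ell$ be a linear form on the component of bidegree $(e,a)$ that
vanishes on all multiples of the listed relations. Let $\omega$
consist of $e$ entries $1$ followed by $a$ entries $t$. Then $(*_n)$
holds. As before, $\ell$ defines a tensor
$f_\ell\in\Hom_K(T_\omega,T'_\omega)$, and we must show that
$f_\ell\in Z$.

A cycle with $e'$ indices $\le e$ and $a'$ indices $>e$ yields
relations of bidegree $(e',a')$, namely the entries of a commutator
like those in \eqref{comm}. As in Lemma \ref{dual}(b), it follows that
$f_\ell$ commutes with all cycles of length $2$, and with the cycles
of length $3$ whose indices are all $>e$. Any other cycle
$E_{ij}E_{jk}E_{ki}$ has $\omega_i=1$. In $U$ we have
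$$
(E_{ij}E_{ji})(E_{ik}E_{ki})=E_{ij}E_{jk}E_{ki}+E_{ij}E_{ik}E_{ji}E_{ki},
$$
and $E_{ji}E_{ki}$ kills $T_\omega$ and $T'_\omega$ because
$\omega_i=1$. So this cycle acts as a product of two cycles of length
$2$, and Theorem \ref{three} applies.
\end{proof}

\section{The minimal cubic relations}\label{mincub}

In this section $\chara K=0$, $d=3$ and $\omega=(t,t,t)$. Let
$\BB\subset U^0$ be the subalgebra generated by the cycles of length
$\le2$. By Lemma \ref{dual} and Proposition \ref{extend},
\begin{equation}\label{quot}
(\JJ_3/S_1\JJ_2)^*\iso\Hom_\BB(T_\omega,T'_\omega)/Z.
\end{equation}
For a dominant weight $\lambda\in\mathbb Z^3$ with sum $3t$, let
$N(\lambda)$ be the simple $\GL_3$-module of highest weight $\lambda$,
and set
$$
\lambda^*=(2t-\lambda_3,\,2t-\lambda_2,\,2t-\lambda_1).
$$
The simplicity assertion in the next lemma is due to Millson and
Toledano Laredo \cite{MT}, who also used the Chevalley involution in
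their study of the operators $E_{ij}E_{ji}$. We include a short proof.

\begin{lemma}\label{sl3}
The $\BB$-modules $N(\lambda)_\omega$ are simple. One has
$N(\lambda)_\omega\iso N(\mu)_\omega$ over $\BB$ if and only if
$\mu=\lambda$ or $\mu=\lambda^*$.
\end{lemma}

\begin{proof}
Set $z'=E_{13}E_{32}E_{21}$. The algebra $\BB$ contains all elements
of $U^0$ of order $\le2$. Therefore $U^0$ is generated by $\BB$, $z$
and $z'$, and modulo the subspace $\BB$ one has
$$
[E_{12}E_{21},E_{23}E_{32}]\equiv z'-z,\qquad
\sum_{i,j,k}E_{ij}E_{jk}E_{ki}\equiv3(z+z').
$$
The commutator lies in $\BB$, and the sum is central in $U$. So $\BB$
and $U^0$ have the same image in the endomorphism ring of
$N(\lambda)_\omega$. This weight space is nonzero, and it is simple
over $U^0$ because $N(\lambda)$ is simple over $U$.

By the branching rule, the $\GL_2$-module of highest weight
$(t+k,t-k)$ occurs in $N(\lambda)$ if and only if $b\le k\le a$, where
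$$
b=|\lambda_2-t|,\qquad a=\min(\lambda_1-t,\,t-\lambda_3).
$$
On its weight space $(t,t)$ the operator $c$ acts by $k(k+1)$. Thus
the eigenvalues of $c$ on $N(\lambda)_\omega$ determine $a$ and $b$.
But $\lambda=\lambda(a,b)$ if $\lambda_2\ge t$, and
$\lambda=\mu(a,b)=\lambda(a,b)^*$ otherwise. So the condition on $\mu$
is necessary.

Conversely, consider the automorphism of $U$ given by
$E_{ij}\mapsto-E_{ji}$ for $i\ne j$ and $E_{ii}\mapsto2t-E_{ii}$.
Twisting by it turns $N(\lambda)$ into $N(\lambda^*)$ and preserves
the weight $\omega$. It sends $E_{ij}E_{ji}$ to $E_{ji}E_{ij}$, and
their difference $E_{ii}-E_{jj}$ vanishes in weight $\omega$. Hence
$N(\lambda)_\omega\iso N(\lambda^*)_\omega$ over $\BB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubics}]
The Cauchy formula for exterior powers gives
$T=\bigoplus_\lambda L_\lambda V\tensor N(\lambda)$, where $\lambda$
runs through the partitions of $3t$ with at most three parts, and
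likewise for $T'$. Therefore
$$
\Hom_\BB(T_\omega,T'_\omega)=\bigoplus_{\lambda,\mu}
\Hom_K(L_\lambda V,L_\mu W)\tensor
\Hom_\BB\bigl(N(\lambda)_\omega,N(\mu)_\omega\bigr).
$$
By Lemma \ref{sl3} the last factor has dimension $1$ if
$\mu\in\{\lambda,\lambda^*\}$, and it vanishes otherwise. By
Proposition \ref{extend}, $Z$ is the sum of the terms with
$\mu=\lambda$. So \eqref{quot} shows that $\JJ_3/S_1\JJ_2$ is the
direct sum of the $L_\lambda V\tensor L_{\lambda^*}W^*$ for which
$\lambda$ and $\lambda^*$ are different partitions. Write
$\{\lambda,\lambda^*\}=\{\lambda(a,b),\mu(a,b)\}$ with $a\ge b\ge0$.
The two weights differ exactly when $b\ge1$, and both are partitions
exactly when $a+b\le t$.
\end{proof}

\begin{remark}
By \cite[Lemma 2.1]{BCV}, $\JJ_2$ is the direct sum of the modules
$L_{(t+u,t-u)}V\tensor L_{(t+v,t-v)}W^*$ with $0\le u,v\le t$,
$u\ne v$ and $u+v$ even. Together with Theorems \ref{main}(b) and
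\ref{cubics} this determines all minimal generators of $\JJ$ in
characteristic $0$.
\end{remark}

\section{Relations of high degree}\label{high}

Let $\chara K=p\ge5$ and $r=p(p-1)$. To prove Theorem \ref{counter} we
construct a map between weight spaces that extends over $\GL_H$ for
every proper subset $H$ of $\{1,\dots,p\}$, but not over $\GL_p$. The
obstruction comes from the homology of the symmetric group $\Sg_r$.
For a sequence $\nu$ of $p$ nonnegative integers with sum $r$, let
$\Sg_\nu\subset\Sg_r$ be the Young subgroup. Set
$$
\eta=(p-1,\dots,p-1),\qquad \rho=(2p-2,\,p-2,\dots,p-2).
$$

\begin{lemma}\label{homology}
There is a simple $K\Sg_r$-module $D$ with the following properties:
\begin{itemize}
\item[(1)] $H_0(\Sg_\nu,D)=0$ for all $\nu$;
\item[(2)] $H_1(\Sg_\nu,D)=0$ if some entry of $\nu$ equals $p-1$, or
if two entries are $\ge p-1$;
\item[(3)] $H_1(\Sg_\rho,D)\ne0$.
\end{itemize}
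\end{lemma}

\begin{proof}
We use the Verlinde category, the quotient of the category of tilting
$\SL_2$-modules by the negligible morphisms \cite{GM}; see also
\cite{BEEO}. It is a symmetric tensor category, and the images $\VV_i$
of the modules $\Sym^iK^2$, $i<p$, satisfy $\VV_{p-1}=0$ and
$\VV_{p-2}\tensor\VV_{p-2}\iso\VV_0$. For even $k$ set
$$
D_k=\Hom(\VV_0,\VV_1^{\tensor k}).
$$
Concretely, the $\SL_2$-invariants in $(K^2)^{\tensor k}$ form the
Specht module of shape $(k/2,k/2)$, and $D_k$ is its quotient by the
radical of the standard bilinear form. This is the simple head of the
Specht module \cite[Sections 4 and 11]{Jam}. We take $D=D_r$.

For $i<p$, the symmetrizing idempotent of $\Sg_i$ on
$\VV_1^{\tensor i}$ has image $\VV_i$. So the symmetrizer on any $p-1$
letters annihilates $D$. Since every $\nu$ has an entry $\ge p-1$,
this proves (1).

For (2) write $\Sg_\nu=\Sg_a\times\Sg'$ with $a\ge p-1$. As
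$H_0(\Sg_a,D)=0$, the Hochschild--Serre spectral sequence gives
$$
H_1(\Sg_\nu,D)=H_0\bigl(\Sg',H_1(\Sg_a,D)\bigr).
$$
If $a=p-1$, then $H_1(\Sg_a,D)=0$ because $p$ does not divide $a!$. If
a second entry of $\nu$ is $\ge p-1$, then $K\Sg'$ contains a
symmetrizer on $p-1$ letters. It acts on the right hand side both as
zero and as the identity. This proves (2).

The group $(\Sg_{p-2})^{p-1}$ has order prime to $p$. Since $p-1$ is
even, its coinvariants in $D$ form the $\Sg_{2p-2}$-module
$$
\Hom\bigl(\VV_0,\VV_1^{\tensor(2p-2)}\tensor
\VV_{p-2}^{\tensor(p-1)}\bigr)\iso D_{2p-2}.
$$
Hence $H_1(\Sg_\rho,D)=H_1(\Sg_{2p-2},D_{2p-2})$, and this space is
dual to $\Ext^1(D_{2p-2},K)$. By James' decomposition numbers for
two-part partitions \cite[Theorem 24.15]{Jam}, the Specht module of
shape $(p-1,p-1)$ has exactly two composition factors, $D_{2p-2}$ and
the trivial module. Its head is $D_{2p-2}$, so it is a non-split
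extension. This proves (3).
\end{proof}

Let $F$ be the dual of the $\GL_p$-module $K^p$. From now on we
identify $\GL_p$ with $\GL(F)$ and write weights with respect to $F$.
Set $\Theta=\Bw^pF$ and
$$
M=F^{\tensor r},\qquad M'=F^{\tensor p^2}\tensor\Theta^{-1}.
$$

\begin{proposition}\label{extension}
There are an exact sequence of $\GL_p$-modules
$$
0\longrightarrow C\longrightarrow\widetilde M
\overset{\pi}{\longrightarrow}M\longrightarrow0
$$
and an equivariant map $\iota\colon\widetilde M\to M'$ such that
\begin{itemize}
\item[(1)] $\widetilde M$ is a quotient of a direct sum of copies of
$M$;
\item[(2)] no weight of $C$ has an entry equal to $p-1$;
\item[(3)] $\iota(C)\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose an exact sequence $0\to\Omega\to K\Sg_r\to D\to0$, and set
$$
\widetilde M=M\tensor_{K\Sg_r}\Omega,\qquad C=\Tor_1^{K\Sg_r}(M,D).
$$
The weight space $M_\nu$ is the permutation module on the cosets of
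$\Sg_\nu$. So $\Tor_i(M,D)_\nu=H_i(\Sg_\nu,D)$. By Lemma
\ref{homology} we get the exact sequence, property (2), and $C\ne0$.
Property (1) holds since $\Omega$ is a quotient of a free module.

Let $L$ be a simple quotient of $C$, and let $v\in L$ be a highest
weight vector, of weight $\nu$. By Lemma \ref{homology}(2) we have
$\nu_2,\dots,\nu_p\le p-2$, and so $\nu_1\ge2p-2$. Thus
$p\le\nu_1-\nu_2<p^2$, and
$$
E_{12}^{(p)}E_{21}^{(p)}v=\binom{\nu_1-\nu_2}{p}\,v\ne0,
$$
where the divided powers are those of $\GL(F)$. It follows that
$(\nu_1-p,\nu_2+p,\nu_3,\dots,\nu_p)$ is a weight of $C$. Lemma
\ref{homology}(2) now forces $\nu_1-p\le p-2$, and so $\nu=\rho$.
Therefore $L=\Theta^{p-2}\tensor F^{(1)}$, where $F^{(1)}$ is the
Frobenius twist.

The Cartier isomorphism \cite[Theorem 7.2]{Ka}, applied to the
differential forms of top degree over the polynomial ring $\Sym F$,
gives an equivariant surjection
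$\Sym F\tensor\Theta\to(\Sym F\tensor\Theta)^{(1)}$. Its component of
degree $p^2+p$ yields a surjection
$$
\Sym^{p^2}F\longrightarrow\Theta^{p-1}\tensor F^{(1)}.
$$
Hence $L$ is a quotient of $M'$. Both $L$ and $M'$ are isomorphic to
their contravariant duals, so $L$ also embeds into $M'$. The resulting
nonzero map $C\to M'$ extends to $\widetilde M$, because
$\Ext^1(M,M')=0$ by (R1) and (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Take $d=p$ and $\omega=(t,\dots,t)$ in Section \ref{cycles}. We have
$m-t=p-1$ and $n-t=p$. Passing to the complementary exterior powers,
we get isomorphisms of $\GL_p$-modules
$$
T\tensor\Theta^m\iso\Bw^r(V^*\tensor F),\qquad
T'\tensor\Theta^m\iso\Bw^{p^2}(W^*\tensor F)\tensor\Theta^{-1}.
$$
A common twist does not affect equivariance, and we suppress it. Then
$T_\omega$ and $T'_\omega$ are the weight spaces of weight $\eta$.
Since $r\le m$ and $p^2=n$, the modules $M$ and $M'$ are direct
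summands of $T$ and $T'$. Condition $(*_m)$ holds, although $(*_n)$
does not. By Lemma \ref{generate}(c), $T$ is generated by its weight
space of weight $\eta$. The same then holds for $M$ and
$\widetilde M$.

By Proposition \ref{extension}(2), $\pi$ is bijective in every weight
with an entry $p-1$. In particular we can define
$$
f=\iota\circ\pi^{-1}\colon M_\eta\to M'_\eta.
$$
Let $H$ be a proper subset of $\{1,\dots,p\}$. Use
$\iota\circ\pi^{-1}$ on the $M_\nu$ with $\nu_i=p-1$ for all
$i\notin H$, and use $0$ on the other weight spaces. This is a
$\GL_H$-equivariant extension of $f$. Suppose that $f$ had a
$\GL_p$-equivariant extension $g\colon M\to M'$. Then $\iota-g\pi$
would vanish on $\widetilde M_\eta$, hence on $\widetilde M$. This is
impossible since $\iota(C)\ne0$.

Composing with the projection $T\to M$ and the inclusion $M'\to T'$,
we regard $f$ as a map $T_\omega\to T'_\omega$. By the equivalence of
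(i) and (ii) in Proposition \ref{extend}, $f\in Z_H$ for all proper
$H$, but $f\notin Z$. By Lemma \ref{dual}, $f=f_\ell$ for a linear
form $\ell$ on $S_p$ that vanishes on $S_1\JJ_{p-1}$ and not on
$\JJ_p$. So $\JJ_p\ne S_1\JJ_{p-1}$.
\end{proof}

\begin{remark}
By Theorem \ref{counter} no constant bounds the degrees of the minimal
relations for all $t,m,n$ and all characteristics, not even all
non-exceptional ones. We have not determined, for given $t,m,n$,
exactly which primes $p\le\min(t,n-t)$ produce minimal relations of
degree $>3$. In particular we leave open whether this ever happens for
$p=2$ or $p=3$.
\end{remark}

\end{document}
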